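# On commuting rational self-maps of surfaces and threefolds

Claude

*Autonomous unpublished manuscript*

**Mathematical classification:** 37F80, 14E05.
**Key words:** commuting maps, rational maps, critical set, Galois covering.

**Abstract.** Let $f,g$ be commuting dominant rational self-maps of a complex projective surface, with no relation between their iterates. We prove that either iterates of $f$ and $g$ preserve a common fibration on a finite cover, or $f$ and $g$ are finite quotients of affine maps of $(\mathbb C^*)^2$ or of an abelian surface. If one of the maps is not birational, the same alternative holds for threefolds, and in every dimension under two standard conjectures.

## 1. Introduction

Let $X$ be a complex projective variety of dimension $n$. We study pairs of dominant rational self-maps of $X$ such that
$$f\circ g=g\circ f. \tag{1}$$
To discard pairs such as two iterates of one map, we require
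$$f^a\circ g^b\neq f^{a'}\circ g^{b'}\quad\text{for all distinct }(a,b),(a',b')\in\mathbb N^2. \tag{2}$$
Both conditions are invariant under birational conjugation.

For rational functions of degree at least 2 in one variable, the answer goes back to Fatou, Julia and Ritt [Fa, Ju, Ri]; see also [Er]. The solutions are power, Chebyshev and Lattès maps, that is, finite quotients of affine maps of $\mathbb C^*$ or of an elliptic curve. In higher dimension, three kinds of pairs have been treated.

1. *Holomorphic polarized maps.* Dinh [Di] classified the polynomial pairs on $\mathbb C^2$ that extend holomorphically to $\mathbb P^2$. Dinh and Sibony [DS] treated endomorphisms of $\mathbb P^k$ with multiplicatively independent degrees, and Ji, Song and Xie [JSX] extended this to normal projective varieties. Kaufmann [Kau] completed the case of $\mathbb P^2$.
2. *Birational maps of surfaces*, by Lamy [La] and Cantat [Ca2].
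3. *Skew products*, for which Nie and Zhao [NZ] recently introduced twisted analogues of Ritt's three families.

The case left open is that of non-invertible maps with indeterminacy points and no given fibration. As far as we know, it was open even for polynomial maps of $\mathbb C^2$, a setting considered by Veselov [Ve].

Let $B$ be a torus $(\mathbb C^*)^n$ or an abelian variety. An *affine map* of $B$ is an isogeny followed by a translation. Such a map is étale.

**Example 1.** The maps $(p(x),y)$ and $(x,q(y))$ commute for all rational functions $p,q$. Thus no group structure can be expected when there is an invariant fibration.

**Example 2.** Commuting rational functions $h_1,h_2$ induce commuting maps of $\mathrm{Sym}^2\mathbb P^1=\mathbb P^2$ [Di, Exemple 4]. Here the natural invariant fibrations live on the double cover $\mathbb P^1\times\mathbb P^1$.

**Example 3.** The polynomial maps $f=(x^2y,xy)$ and $g=(x^2,y^2)$ satisfy (1) and (2). The map $f$ is birational with exponential degree growth. Hence no lift of an iterate of $f$ to a finite cover preserves a fibration.

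**Example 4.** Multiplication by 2 and by 3 on an abelian surface induce commuting rational self-maps of its Kummer surface.

We call the pair $(f,g)$ *fibred* if, for some $m\ge1$, the maps $f^m,g^m$ lift to commuting rational self-maps of a generically finite cover $Y$ of $X$, and these lifts descend along a dominant rational map $Y\dashrightarrow Z$ with $0<\dim Z<n$.

We call the pair *affine* if $X$ is birational to $B/H$, where $B$ is a torus or an abelian variety and $H$ is a finite group of affine automorphisms, in such a way that $f$ and $g$ are induced by affine maps of $B$.

**Theorem 1.** *On a complex projective surface, every pair of dominant rational self-maps satisfying (1) and (2) is fibred or affine.*

For higher dimensions, let $(\mathrm H_n)$ denote the following two statements.

* (a) Every non-uniruled smooth projective $n$-fold with an action of a finite group has an equivariant terminal projective model with semi-ample canonical divisor.
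* (b) Every smooth projective $n$-fold of Kodaira dimension 0 has virtually abelian fundamental group.

Both are conjectured for all $n$ and known for $n\le3$. Statement (a) follows from the minimal model program and abundance [KM, K+]. Statement (b) is classical for surfaces and is proved in [NS] for threefolds.

**Theorem 2.** *Let $f,g$ satisfy (1) and (2) on a variety of dimension $n\geq 2$, and suppose that they are not both birational. If $n\le3$, or more generally if $(\mathrm H_n)$ holds, then $(f,g)$ is fibred or affine.*

**Corollary 1.** *Let $f,g$ be dominant polynomial self-maps of $\mathbb C^n$ satisfying (1) and (2). Suppose that $n=2$, or that $n=3$ and they are not both birational. If $(f,g)$ is not fibred, there are a dominant morphism $\pi:(\mathbb C^*)^n\to\mathbb C^n$ and affine maps $f_B,g_B$ of $(\mathbb C^*)^n$ such that $f\circ\pi=\pi\circ f_B$ and $g\circ\pi=\pi\circ g_B$.*

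Theorem 1 reduces the problem on surfaces to maps that preserve a fibration. We do not describe those further, and we do not treat birational pairs in dimension at least 3.

Our starting point is an idea of Dinh [Di, Proposition 1]: the chain rule, applied to a commutative square, compares critical sets and leads to finiteness of their orbits. A rational map can contract its critical components, so the argument does not apply directly to $f$ and $g$. We apply it to the branch locus of an infinite tower of Galois coverings, to all of which one element $f^ag^b$ lifts, with $a,b\in\mathbb Z$.

Three other ideas are borrowed. The choice of $f^ag^b$ is modelled on Willis's theory of the scale of commuting automorphisms [Wi]. Lifting a map to a Galois closure in order to bound the genus is familiar in dimension one from Ritt and Pakovich [Ri, Pa]. The construction of eigenfunctions from invariant divisors follows Cantat [Ca1].

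Section 2 constructs the tower and Section 3 controls its branch locus. The last three sections treat three cases: birational pairs, towers with a member that is not rationally connected, and rationally connected towers.

## 2. Some properties of the sequences of iterates

From now on $n\ge2$ and $(f,g)$ satisfies (1) and (2). Put $K=\mathbb C(X)$ and fix an algebraic closure $\overline K$. All field homomorphisms are $\mathbb C$-linear. We also write $f,g$ for the induced endomorphisms of $K$, so that $\deg f=[K:fK]$. Geometric properties of a function field are those of a smooth projective model. The Kodaira dimension is denoted by $\kappa$ and the irregularity by $q$.

Let $u$ be an endomorphism of a finite extension $K'$ of $K$. A *lift* of $u|_{K'}$ is an automorphism of $\overline K$ that extends it. The lifts form a coset $\alpha\,\mathrm{Gal}(\overline K/K')$. A lift of $f$ or $g$, with no field specified, means a lift of $f|_K$ or $g|_K$.

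**Lemma 1.** *Let $F$ be an algebraically closed field with $\mathbb C\subsetneq F\subsetneq\overline K$. If $f^m$ and $g^m$ have lifts $\alpha,\beta$ that map $F$ into itself, then $(f,g)$ is fibred.*

*Proof.* Comparing transcendence degrees gives $\alpha F=\beta F=F$. The stabilizer $S$ of $F$ in $\mathrm{Gal}(\overline K/K)$ is open, because $F$ is the algebraic closure of a finitely generated field. Let $K_F$ be the fixed field of $S$.

Since $\alpha K\subset K$, we have $\alpha^{-1}S\alpha\subset S$, and so $\alpha K_F\subset K_F$. The same holds for $\beta$. The element $(\alpha\beta)^{-1}\beta\alpha$ lies in $S$, so $\alpha$ and $\beta$ commute on $K_F$.

The minimal polynomial over $K_F$ of an element of $F$ has all its roots in $F$. Hence $F$ is algebraic over $F\cap K_F$. Take for $Y$ and $Z$ models of $K_F$ and $F\cap K_F$. ∎

**Lemma 2.** *Let $B$ be a torus or an abelian variety of dimension $n$, with $\mathbb C(B)\subset\overline K$. Suppose that lifts of $f$ and $g$ induce affine maps $f_B,g_B$ of $B$. Let $R$ be a nonempty finite set of prime divisors of $B$ with $R\subset f_B(R)$ and $R\subset g_B(R)$. Then $(f,g)$ is fibred.*

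*Proof.* Both maps permute $R$. Choose $C\in R$ and $m\ge1$ with $f_B^m(C)=g_B^m(C)=C$. Let $T$ be the identity component of the group of translations preserving $C$. It is preserved by the linear parts of $f_B^m$ and $g_B^m$. If $T\ne0$, apply Lemma 1 to the algebraic closure of $\mathbb C(B/T)$.

Suppose that $T=0$. Then $C$ is of logarithmic general type [Ab], so every dominant endomorphism of $C$ has finite order [Ii, Chapter 11]. Thus an iterate of $f_B$ fixes $C$ pointwise. Its fixed locus is a union of cosets of a subgroup, and $C$ is not a coset. This iterate is therefore the identity of $B$. As $K\cdot\mathbb C(B)$ is finite over $\mathbb C(B)$, the map $f$ has finite order, contrary to (2). ∎

For the rest of this section, assume that
$$D:=\deg f\cdot\deg g>1.$$
Put $\varphi=fg$. Let $L$ be the direct limit of $K\xrightarrow{\varphi}K\xrightarrow{\varphi}\cdots$. It is the union of the finite extensions $\varphi^{-r}K$ of $K$, and we embed it in $\overline K$.

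The maps $f$ and $g$ extend to commuting automorphisms of $L$. By (2), they generate a group $\Gamma\simeq\mathbb Z^2$. We identify $f^ag^b$ with $(a,b)\in\mathbb R^2$ and put $|f^ag^b|=\max(|a|,|b|)$, but we write the group law multiplicatively. For $u\in\Gamma$ we have
$$uK\subset\varphi^{-|u|}K. \tag{3}$$

Let $P$ be the set of $u\in\Gamma$ such that $uM\subset M$ for some finite extension $M$ of $K$ in $L$. Equivalently, there is an $r$ such that $u^iK\subset\varphi^{-r}K$ for all $i\ge0$. The second description shows that $P$ is a semigroup. It contains $f$ and $g$.

**Lemma 3.** *There are $v\in P\setminus\{1\}$ and $w\in\Gamma$ such that $v^iw\notin P$ for every $i\geq0$.*

*Proof.* For $u\in\Gamma$, let $F_k(u)$ be the compositum of $K,uK,\dots,u^kK$. We have $F_{k+1}(u)=F_k(u)\cdot uF_k(u)$ and $uF_{k-1}(u)\subset F_k(u)$. Hence
$$[F_{k+1}(u):F_k(u)]\le[uF_k(u):uF_{k-1}(u)]=[F_k(u):F_{k-1}(u)].$$
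These degrees are eventually equal to an integer $s(u)\ge1$, and
$$h(u):=\lim_{k\to\infty}\frac1k\log[F_k(u):K]=\log s(u).$$
Thus $h(u)=0$ for $u\in P$, and $h(u)\ge\log2$ for $u\notin P$.

For $u,u'\in\Gamma$ and $j\ge1$, the inclusion (3) gives
$$F_k(uu')\subset\varphi^{-k|u'|}F_k(u),\qquad F_k(u^j)\subset F_{jk}(u)\subset\varphi^{-j|u|}F_k(u^j).$$
Moreover, $[\varphi^{-r}M:K]=D^r[M:K]$ for every finite extension $M$ of $K$ in $L$. It follows that
$$h(uu')\le h(u)+|u'|\log D,\qquad h(u^j)=jh(u).$$
So $h$ extends to a positively homogeneous Lipschitz function on $\mathbb R^2$.

This function vanishes on the closed convex cone generated by $P$, whereas $h(\varphi^{-1})=\log D>0$. The cone therefore has a boundary ray. It lies in a closed half-plane $\Pi$ whose boundary contains that ray.

If the ray had irrational slope, there would be lattice points outside $\Pi$ arbitrarily close to it. Such points would satisfy $h<\log2$, and so would belong to $P$. This is impossible. Hence the ray contains a lattice point $v\ne1$, and $v\in P$ because $h(v)=0$. Take for $w$ any lattice point outside $\Pi$. ∎

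Fix such $v$ and $w$. Let $K'$ be the compositum of the fields $v^iK$, $i\ge0$. It is finite over $K$ and stable under $f$, $g$ and $v$. By (2), the endomorphism $v|_{K'}$ has infinite order.

Let $N$ be a finite Galois extension of $K'$, and let $u$ be a product of copies of $f,g,v$. Define the pull-back
$$u^*N=K'\cdot\alpha N,$$
where $\alpha$ is any lift of $u|_{K'}$. This does not depend on $\alpha$. It is Galois over $K'$, and its group is isomorphic to a subgroup of $\mathrm{Gal}(N/K')$. The operations $f^*,g^*,v^*$ commute with each other and with composita.

Let $\mathcal N$ be the set of finite Galois extensions $N$ of $K'$ such that $v^*N=N$ and $[N:K']$ has no prime factor greater than $D$. It is closed under composita and under $f^*$ and $g^*$. Its union $N_\infty$ is therefore a Galois extension of $K'$, mapped into itself by every lift of $f|_{K'}$ and $g|_{K'}$. "For large $N$" will mean for all $N\in\mathcal N$ containing some fixed member.

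**Proposition 1.** *The extension $N_\infty/K'$ is infinite.*

*Proof.* Call a finite extension $M\subset L$ of $K'$ *cartesian* if $K'\cdot vM=M$. A compositum of two cartesian extensions is cartesian.

We first show that their degrees are unbounded. Otherwise there is a largest one, $M_*$. The field $M=M_*\cdot wM_*$ is stable under $v$. The fields $M_i=K'\cdot v^iM$ therefore decrease, and they satisfy $M_{i+1}=K'\cdot vM_i$. For large $i$, the field $M_i$ is cartesian, so it is contained in $M_*$. Then $v^iwM_*\subset M_*$, contrary to Lemma 3.

Now let $M=K'(\theta)$ be cartesian, and let $N$ be its Galois closure over $K'$. Let $Q$ be the minimal polynomial of $\theta$, and let $Q^v$ be obtained by applying $v$ to its coefficients. The element $v\theta$ generates $M$ over $K'$ and is a root of $Q^v$. So $Q^v$ is its minimal polynomial. The splitting field of $Q^v$ over $K'$ is thus equal both to $N$ and to $v^*N$.

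Finally, $M$ lies in some $\varphi^{-r}K$, which is obtained from $K$ by successive extensions of degree $D$. Hence $[N:K']$ has no prime factor greater than $D$, and $N\in\mathcal N$. ∎

## 3. Coverings and critical sets

In this section we assume that $D>1$ and that $(f,g)$ is not fibred.

**Lemma 4.**

1. *Every $N\in\mathcal N$ satisfies $\kappa(N)\le0$.*
2. *Either every $N\in\mathcal N$ is rationally connected, or $N$ is non-uniruled for large $N$.*
3. *If some member of $\mathcal N$ has $q>0$, then $N$ has maximal Albanese dimension for large $N$.*

*Proof.* Let $I(N)\subset N$ be one of the following three subfields:

* the field generated by ratios of regular pluricanonical forms of equal weight;
* the function field of the base of the maximal rationally connected fibration;
* the function field of the Albanese image.

Every embedding $N\to N'$ sends $I(N)$ into $I(N')$. For the second field, see [Ko, IV.5]; this base is not uniruled, by [GHS].

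The algebraic closure of $\bigcup_N I(N)$ is therefore stable under the lifts of $f|_{K'}$ and $g|_{K'}$. By Lemma 1, either $I(N)=\mathbb C$ for all $N$, or $I(N)$ has transcendence degree $n$ for large $N$. This proves assertions 2 and 3.

For assertion 1, it remains to exclude general type. A lift of $v|_{K'}$ maps $N$ into itself and has infinite order there. On a variety of general type, every dominant rational self-map has finite order [Ii]. ∎

**Lemma 5.** *If $x\in K'$ and $vx=cx$ with $c\in\mathbb C$, then $x$ is constant.*

*Proof.* The fixed field of $v$ in $K'$ is stable under $f$ and $g$. It has transcendence degree less than $n$, since $v$ has infinite order. By Lemma 1 it equals $\mathbb C$.

Suppose that $x$ is not constant. The functions $fx/x$ and $gx/x$ are fixed by $v$, so they are constant. Lemma 1, applied to the algebraic closure of $\mathbb C(x)$, gives a contradiction. ∎

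The next statement is our version of Dinh's finiteness argument. Let $X'$ be a smooth projective model of $K'$.

**Proposition 2.** *If $q(X')=0$, only finitely many prime divisors of $X'$ ramify in $N_\infty$. In particular, $\mathrm{Gal}(N_\infty/K')$ is topologically finitely generated.*

*Proof.* Let $\Sigma_N$ be the finite set of prime divisors of $X'$ that ramify in $N$. Put $\Sigma=\bigcup_N\Sigma_N$.

Call a prime divisor $C$ *ordinary* if $v:X'\dashrightarrow X'$ is étale at its generic point. Its image $v(C)$ is then a prime divisor. The Galois covering defined by $N\in\mathcal N$ is isomorphic to each component of its own pull-back by $v$. The chain rule in the resulting commutative square gives
$$C\in\Sigma_N\iff v(C)\in\Sigma_N\qquad\text{for ordinary }C. \tag{4}$$

Let $\mathcal E$ consist of the following prime divisors:

* those that are not ordinary;
* those that are images of divisors that are not ordinary;
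* those that are not the image of any prime divisor of $X'$.

The set $\mathcal E$ is finite. Indeed, divisors of the last kind are images of exceptional divisors on a fixed resolution of $v$.

Suppose that $\Sigma$ is infinite. Choose $N_0\subset N_1\subset\cdots$ in $\mathcal N$ such that $\Sigma\cap\mathcal E\subset\Sigma_{N_0}$ and each set $S_i=\Sigma_{N_{i+1}}\setminus\Sigma_{N_i}$ is nonempty. The sets $S_i$ are pairwise disjoint and do not meet $\mathcal E$.

By (4), $v$ maps $S_i$ into itself. Each member of $S_i$ is the image of at least one prime divisor. Every such divisor is ordinary, and so belongs to $S_i$ by (4). Thus $v$ permutes $S_i$. For $\Delta_i=\sum_{C\in S_i}C$, we obtain
$$v^*\Delta_i=\Delta_i+E_i,$$
where $E_i$ is supported on the finitely many divisors contracted by $v$.

The group $\mathrm{Pic}(X')$ is finitely generated, since $q(X')=0$. So there are integers $a_i$, almost all zero but not all zero, such that $\sum a_iE_i=0$ and $\sum a_i\Delta_i$ is the divisor of a function $x$. This function is not constant, and $\mathrm{div}(vx)=\mathrm{div}(x)$. This contradicts Lemma 5.

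Hence $\Sigma$ is finite. By purity of the branch locus, $\mathrm{Gal}(N_\infty/K')$ is a quotient of the profinite completion of the finitely generated group $\pi_1(X'\setminus\bigcup_{C\in\Sigma}C)$. ∎

The following lemma lets us return from $K'$ to $K$.

**Lemma 6.** *Let $W\subset\Omega^1_{\overline K/\mathbb C}$ be a finite-dimensional complex vector space, stable under all lifts of $f|_{K'}$ and $g|_{K'}$. Then $W$ is stable under $\mathrm{Gal}(\overline K/K)$ and under all lifts of $f$ and $g$. The fixed field $K_W$ of the kernel of $\mathrm{Gal}(\overline K/K)\to\mathrm{GL}(W)$ is a finite Galois extension of $K$, and it is stable under these lifts.*

*Proof.* Let $\mathcal G$ be the group of automorphisms of $\overline K$ that preserve $W$. It contains all lifts of $f|_{K'}$, hence it contains $\mathrm{Gal}(\overline K/K')$. Choose $r$ with $\varphi^rK'\subset K$, and a lift $\alpha\in\mathcal G$ of $\varphi^r|_{K'}$. Then $\mathcal G$ contains
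$$\alpha\,\mathrm{Gal}(\overline K/K')\,\alpha^{-1}=\mathrm{Gal}(\overline K/\varphi^rK')\supset\mathrm{Gal}(\overline K/K).$$
Consequently it contains all lifts of $f$ and $g$.

The kernel $S$ is open, because a basis of $W$ is defined over a finite extension of $K$. If $\beta$ is a lift of $f$ or $g$, then $\beta^{-1}S\beta\subset S$. Hence $\beta K_W\subset K_W$. ∎

## 4. Proof of the theorems: first case

Here $X$ is a surface and $f,g$ are birational. This case follows from known results.

By Cantat [Ca2, Théorème B], a birational map that commutes with a birational map of first dynamical degree greater than 1 has an iterate in the group generated by the latter. So (2) forces the first dynamical degree of $f$ to be 1.

By [DF, Theorem 0.2], there are then two possibilities. In the first, $f$ preserves a unique fibration. This fibration is also preserved by $g$, and the pair is fibred.

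In the second, an iterate of $f$ lies in $\mathrm{Aut}^0$ of a projective model of $X$. Choose the iterate so that the Zariski closure $B$ of the group it generates is connected. The commutative group $B$ has positive dimension and commutes with $f$ and $g$.

If its general orbits are curves, the pair is fibred. Otherwise $X$ is birational to $B$, and $f,g$ are translations. If $B$ has a one-dimensional algebraic subgroup, the pair is again fibred. If it has none, then $B$ is an abelian surface by Chevalley's theorem, and the pair is affine.

In the two remaining cases we assume that $D>1$, that $(f,g)$ is not fibred, and that $(\mathrm H_n)$ holds. We must prove that $(f,g)$ is affine.

## 5. Proof of the theorems: second case

Suppose that some member of $\mathcal N$ is not rationally connected. This is the only case in which $(\mathrm H_n)$ is used. By Lemma 4 and $(\mathrm H_n)$(a), we have $\kappa(N)=0$ for large $N$.

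**Lemma 7.** *Some member of $\mathcal N$ has positive irregularity.*

*Proof.* By Proposition 1, there is a strictly increasing sequence $N_0\subset N_1\subset\cdots$ in $\mathcal N$ with $\kappa(N_i)=0$. Let $Y_i$ be a model of $N_i$ given by $(\mathrm H_n)$(a) for the group $\mathrm{Gal}(N_i/N_0)$. Its canonical divisor is torsion. Let $\pi_i:Y_i\to Z_i$ be the quotient map, so that $Z_i$ is a model of $N_0$.

Choose a nonzero regular $m$-canonical form $\omega$ of $N_0$. Its pull-back to $Y_i$ has an effective, numerically trivial divisor, which must be zero. If $R_i$ is the ramification divisor of $\pi_i$, then
$$0=\pi_i^*\,\mathrm{div}_{Z_i}(\omega)+mR_i.$$
Both terms are effective, so both vanish. Thus $\pi_i$ is étale in codimension one, $Z_i$ is klt, and $\omega$ has order zero along every prime divisor of $Z_i$.

Since $Y_0$ is terminal, $\omega$ has positive order along every divisor that is exceptional over $Y_0$. Hence every prime divisor of $Z_i$ appears on $Y_0$.

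Fix a resolution $Y'$ of $Y_0$. The map $Y'\dashrightarrow Z_i$ extracts no divisor. By the negativity lemma, the divisors it contracts are numerically independent, so there are at most $\rho(Y')$ of them. They include all divisors of $Y'$ that ramify in $N_i$.

The set of these ramified divisors increases with $i$, so it is constant for $i\geq i_0$. Consequently no divisor of $Z_{i_0}$ ramifies in any $N_i$. The normalizations $\widetilde Z_i$ of $Z_{i_0}$ in $N_i$ form a tower of Galois coverings of a klt variety, all étale in codimension one. In such a tower, all but finitely many of the maps $\widetilde Z_{i+1}\to\widetilde Z_i$ are étale [GKP, Theorem 1.1].

For large $i$, the infinite group $\mathrm{Gal}(\bigcup_jN_j/N_i)$ is therefore a quotient of the profinite fundamental group of a smooth model of $N_i$. By $(\mathrm H_n)$(b), this quotient is abelian once $i$ is large enough. The first homology group of that model is then infinite, so $q(N_i)>0$. ∎

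**Proposition 3.** *The pair $(f,g)$ is affine, and $B$ is an abelian variety.*

*Proof.* By Lemmas 4 and 7, every large $N$ has Kodaira dimension 0 and maximal Albanese dimension. By Kawamata's theorem [Kaw], a variety with these two properties is birational to an abelian variety.

The space $W$ of regular 1-forms of $N$ thus has dimension $n$, and it is the same for all large $N$. It is stable under the lifts of $f|_{K'}$ and $g|_{K'}$, so Lemma 6 applies.

The field $K_W$ is contained in $N$. The forms in $W$ are defined over $K_W$, and they are regular there because their pull-backs to $N$ are regular. So $K_W$ has maximal Albanese dimension, and $0\le\kappa(K_W)\le\kappa(N)=0$. By the same theorem, $K_W=\mathbb C(B)$ for an abelian variety $B$.

Every dominant rational self-map of $B$ is affine. This applies to the elements of $H=\mathrm{Gal}(K_W/K)$ and to the lifts of $f$ and $g$. ∎

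## 6. Proof of the theorems: third case

Suppose now that every member of $\mathcal N$ is rationally connected. In particular $q(X')=0$, so $G=\mathrm{Gal}(N_\infty/K')$ is topologically finitely generated by Proposition 2.

We use the uniform Jordan property. There is an integer $J=J(n)$ such that every finite group of birational self-maps of a rationally connected $n$-fold has an abelian subgroup of index at most $J$. This is due to Serre for $n=2$ [Se], and to Prokhorov–Shramov and Birkar in general [PS, Bi].

Put $V=\overline K^*/\mathbb C^*$. This is a vector space over $\mathbb Q$.

**Lemma 8.** *There is a nonzero finite-dimensional subspace $V_0\subset V$ that is stable under all lifts of $f|_{K'}$ and $g|_{K'}$.*

*Proof.* The group $G$ has finitely many open subgroups of index at most $J$. Their intersection is open. By the Jordan property, its image in each $\mathrm{Gal}(N/K')$ is abelian, so it is abelian.

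Choose $N_0\in\mathcal N$ such that $A=\mathrm{Gal}(N_\infty/N_0)$ is abelian. This group is infinite and topologically finitely generated, and its order involves only primes at most $D$. So for some prime $\ell$, the space
$$\Xi=\mathrm{Hom}_{\rm cont}(A,\mathbb Q_\ell)$$
is nonzero and finite-dimensional. Restriction identifies it with the corresponding space for any open subgroup of $A$.

Fix a compatible system of $\ell$-power roots of unity in $\mathbb C$. For $N\in\mathcal N$, Kummer theory gives a map
$$(N^*/\mathbb C^*)\otimes\mathbb Q_\ell\longrightarrow\mathrm{Hom}_{\rm cont}(\mathrm{Gal}(\overline K/N),\mathbb Q_\ell). \tag{5}$$
It is injective because $N^*/\mathbb C^*$ is a free abelian group. It is compatible with embeddings of fields.

Since $q(N)=0$, every nonempty Zariski open subset $U$ of a smooth model satisfies $H^1(U,\mathbb Z)=\mathcal O(U)^*/\mathbb C^*$. The image of (5) therefore contains every character that is unramified over some such $U$. By Proposition 2, all elements of $\Xi$ have this property. We may thus regard $\Xi$ as a subspace of $V\otimes_{\mathbb Q}\mathbb Q_\ell$.

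Let $\alpha$ be a lift of $f|_{K'}$ or $g|_{K'}$. Choose $N_1\in\mathcal N$ containing $N_0$ and $\alpha N_0$. For $\xi\in\Xi$, the element $\alpha\xi$ corresponds under (5) to the character
$$\gamma\longmapsto\xi(\alpha^{-1}\gamma\alpha)$$
of $\mathrm{Gal}(\overline K/N_1)$. Since $\alpha N_\infty\subset N_\infty$, this character factors through $\mathrm{Gal}(N_\infty/N_1)$. So $\alpha\Xi\subset\Xi$, and equality holds by dimension.

Take for $V_0$ the smallest $\mathbb Q$-subspace of $V$ such that $\Xi\subset V_0\otimes\mathbb Q_\ell$. ∎

Let $W$ be the complex span of the forms $dx/x$ with $[x]\in V_0$. Taking residues shows that $\dim_{\mathbb C}W=\dim_{\mathbb Q}V_0$. Lemma 6 applies to $W$.

**Lemma 9.** *The space $W$ has dimension $n$, and it spans $\Omega^1_{\overline K/\mathbb C}$ over $\overline K$.*

*Proof.* Apply Lemma 1 to the algebraic closure of the field generated by the functions $x$ with $[x]\in V_0$. This field must be $\overline K$, which proves the second assertion.

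Let $F$ be the field generated by all ratios
$$\frac{\omega_1\wedge\dots\wedge\omega_n}{\omega'_1\wedge\dots\wedge\omega'_n},\qquad\omega_i,\omega'_i\in W,$$
with nonzero denominator. It is finitely generated, and every lift of $f$ or $g$ maps it *onto* itself. By Lemma 1, its transcendence degree is $0$ or $n$.

Suppose that it is $n$, and let $\alpha$ be a lift of $f$. Then $\alpha(KF)\subset KF$, and these two fields have the same finite degree over $F$. They are therefore equal. It follows that $[KF:fK]=[KF:K]$, so $\deg f=1$. In the same way $\deg g=1$, contrary to $D>1$.

Thus $F=\mathbb C$. By Cramer's rule, $n$ elements of $W$ that are independent over $\overline K$ span $W$ over $\mathbb C$. ∎

**Proposition 4.** *The pair $(f,g)$ is affine, and $B=(\mathbb C^*)^n$.*

*Proof.* Let $[x]\in V_0$. The group $\mathrm{Gal}(\overline K/K_W)$ fixes $dx/x$, so it multiplies $x$ by constants. These constants are roots of unity, since $x$ has finitely many conjugates. Hence a power of $x$ lies in $K_W$.

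It follows that $\Lambda=V_0\cap(K_W^*/\mathbb C^*)$ is a free abelian group of rank $n$. Choose $x_1,\dots,x_n\in K_W^*$ representing a basis. They are algebraically independent by Lemma 9. Regard them as the coordinates of $B=(\mathbb C^*)^n$, so that $K_W$ is a finite extension of $\mathbb C(B)$.

The group $H=\mathrm{Gal}(K_W/K)$ and the lifts of $f$ and $g$ map $\Lambda$ into itself. They therefore induce affine maps of $B$. Fix lifts of $f$ and $g$, with induced maps $f_B$ and $g_B$.

Let $R$ be the finite set of prime divisors of $B$ that ramify in $K_W$. We apply the chain rule once more. Let $C\in R$, and let $E$ be a divisorial valuation of $K_W$ above $C$ with ramification index $e(E/C)>1$. Choose a divisorial valuation $E'$ of $K_W$ that is mapped to $E$ by the lift of $f$. It lies above a component $C'$ of $f_B^{-1}(C)$. Since $f_B$ is étale, multiplicativity of ramification indices gives
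$$e(E'/C')=e(E'/E)\,e(E/C)>1.$$
So $C'\in R$. We have shown that $R\subset f_B(R)$, and likewise $R\subset g_B(R)$.

By Lemma 2, $R$ is empty. By purity, the normalization of $B$ in $K_W$ is a connected finite étale covering of $B$, hence a torus isogenous to $B$. Its characters belong to $\Lambda$, so the covering is trivial. Therefore $K_W=\mathbb C(B)$, and $X$ is birational to $B/H$. ∎

Propositions 3 and 4 prove Theorem 2. Together with Section 4, they prove Theorem 1.

*Proof of Corollary 1.* By Theorems 1 and 2, the pair is affine. Let $\pi:B\dashrightarrow\mathbb C^n$ be the quotient map. Let $R$ be the set of prime divisors along which some coordinate of $\pi$ has a pole.

The coordinates of $\pi\circ f_B=f\circ\pi$ are polynomials in those of $\pi$, so their poles lie in $R$. Every component of $f_B^{-1}(C)$, for $C\in R$, therefore belongs to $R$. Thus $R\subset f_B(R)$, and likewise $R\subset g_B(R)$.

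By Lemma 2, $R$ is empty, so $\pi$ is a morphism. Since $\pi$ is not constant, $B$ is not an abelian variety. Hence $B$ is a torus. ∎
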